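# Tournament Isomorphism in Time $n^{O(\log\log n)}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm that decides isomorphism of $n$-vertex tournaments in time $n^{O(\log\log n)}$. The class of all tournaments is the only hereditary class of tournaments without a known polynomial-time test, and it is a recognized bottleneck for general graph isomorphism. In the literature, the exponent $O(\log n)$ obtained by Babai and Luks in 1983 has been lowered only by a factor of $(\log\log n)^{1/6}$. Our proof has three parts. First, we show that a recursion on much smaller tournaments succeeds unless the input carries a highly regular closure system. Second, we use an orthogonal matrix attached to the tournament to show that such a system has closed sets of nearly the largest possible size. Third, we count the copies of such a set and conclude that its symmetry group cannot be solvable, which is impossible in a tournament.

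## 1 Introduction

A tournament is a directed graph with exactly one arc between any two vertices. The tournament isomorphism problem asks whether two given tournaments admit an arc-preserving bijection. We study it as part of the program of classifying hereditary classes by the complexity of their isomorphism problem.

Schweitzer [20] conjectured that on every graph class with finitely many forbidden induced subgraphs, isomorphism is either solvable in polynomial time or as hard as on general graphs. He proved this for all but finitely many pairs of forbidden graphs (see also [4]). For directed graphs the same question meets an old obstacle at once. Forbidding the two-vertex digraphs with no arc and with two arcs yields the tournaments, and neither alternative is known for them. Neuen [16] recently gave a polynomial-time test for every proper hereditary class of tournaments. We treat the remaining class.

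**Theorem 1.** *The set of isomorphisms between two tournaments on $n$ vertices can be computed deterministically in time $n^{O(\log\log n)}$.*

**Corollary 2.** *If the dichotomy conjectured in [20] extends to directed graphs, then tournament isomorphism is solvable in polynomial time or graph isomorphism is solvable in time $n^{O(\log\log n)}$.*

*Contribution.* The algorithm of Babai and Luks [2] halves a tournament by individualizing one vertex. We show that $O(\log\log n)$ vertices suffice to reduce its size from $n$ to $n^{1-\varepsilon}$. This requires three techniques.

The first is a refinement procedure that compares small closed sets, rather than tuples, and keeps all admissible bijections between them. If it does not yield the desired reduction, it terminates with a *closure system*: a matroid whose flats are tiny, together with partial symmetries whose orbits outside each flat are huge.

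The second is an analysis of closure systems by means of an orthogonal matrix. We show that either the number of orbits can be squared by fixing six more vertices, or four columns of the matrix are strongly correlated. This correlation turns small orbits into large flats, much as the Fourier transform turns small subspaces into large ones.

The third is a counting argument for the copies of a large flat. It shows that the flat cannot have invariant subsets of all intermediate sizes, while solvability of its automorphism group provides such subsets.

*Related work.* Babai [1] gave a quasipolynomial isomorphism test for all graphs. Chen and Li [5] and Hajiaghayi and JafariRaviz [11] recently obtained the exponent $o(\log n)$. The bound $n^{O(\log n/(\log\log n)^{1/6})}$ of [11] is also the best we know in the literature for tournaments. Qiao and Zhang [18] put group isomorphism in P and point to tournaments as the next bottleneck. A bound of the same form as ours has been announced for strongly regular graphs [24]. We use no result of these papers. Before [16], polynomial-time tests were found for tournaments of bounded twin-width [8] and bounded VC dimension [19].

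Several ingredients have precedents. Closure operators are combined with group-theoretic algorithms in [9], and sets of cosets are treated as combinatorial objects in [21]. Our refinement is a version of Hella's bijective pebble game [12]. The matroid of a closure system is a finite analogue of algebraic closure in structures with few types [6]. The question of how regular an antisymmetric structure can be also underlies [13].

*Structure of the paper.* After the preliminaries (Section 2) we develop the algorithmic tools (Section 3) and the refinement procedure (Section 4). We then establish basic properties of closure systems (Section 5), find correlated columns (Section 6), derive large flats from them (Section 7), and show that closure systems do not exist (Section 8). Section 9 assembles the algorithm.

## 2 Preliminaries

Logarithms are binary. A *solvable coset* is either empty or a set of bijections $g\Gamma$, where $\Gamma$ is a solvable permutation group given by generators. We use the following known results.

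**Theorem 3.**

1. *The automorphism group of a tournament has odd order and is therefore solvable [7].*
2. *A primitive solvable group of degree $t$ has order at most $t^4$ [17, 23]. It has a set of at most four points with trivial pointwise stabilizer [22].*
3. *Given a solvable coset, one can compute in polynomial time its elements that preserve given colorings, its intersection with another coset [14, 2], and its elements that map one given hypergraph to another [15].*

We also apply part 3 to induced actions on explicitly listed sets, such as the set of pairs.

The *coherent coloring* of a tournament is the isomorphism-invariant coloring of vertex pairs computed in polynomial time by the two-dimensional Weisfeiler–Leman algorithm. The matrices that are constant on its color classes form an algebra, which is closed under transposition and contains the adjacency matrix. The coloring is *homogeneous* if the diagonal is a single color. In that case every color is a regular digraph, and its out-degree is called its *valence*.

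For a matrix $M$, we write $\|M\|$ for the operator norm and $\|M\|_F$ for the Frobenius norm. The all-ones matrix is $J$.

**Lemma 4.** *Let $A$ be the skew-symmetric $\pm1$ adjacency matrix of a regular tournament on $m\ge5$ vertices. Some polynomial in $A$ is a real orthogonal matrix $U$ with diagonal entries $1/m$, such that $|U(x,y)|,|U(y,x)|\ge 1/(2\sqrt m)$ for some $x\ne y$.*

*Proof.* The number $m$ is odd. Deleting one vertex leaves a matrix of even order that is congruent to $J-I$, and hence invertible, modulo 2. So the all-ones vector spans the kernel of $A$. Obtain $U_0$ from $A$ by replacing each nonzero eigenvalue $i\theta$ with $i\operatorname{sign}\theta$, and put $U=U_0+J/m$. This matrix is orthogonal and a polynomial in $A$. The matrix $U_0$ is skew-symmetric with rows of squared norm $1-1/m$, so it has an entry of absolute value at least $1/\sqrt m$. ∎

## 3 Solved sets

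In this section we collect tools for confining the isomorphisms to a solvable coset. Let $T,T'$ be tournaments with distinguished tuples $P,P'$, and let $V$ be the vertex set of $T$. All constructions are performed in both tournaments, and we usually mention only $T$.

**Definition 1.** Let $I$ and $I'$ be sets constructed from $(T,P)$ and $(T',P')$ in an isomorphism-invariant way. We call $I$ *solved* if we have computed a solvable coset of bijections $I\to I'$ that contains the map induced by each isomorphism $(T,P)\to(T',P')$.

Once $V$ is solved, Theorem 3 yields the isomorphisms themselves.

**Lemma 5.** *The union of a list of solved vertex sets can be solved in polynomial time. If $I$ is solved and sets $V_i\subseteq V$ are invariantly assigned to the elements $i\in I$, then $\bigcup V_i$ can be solved in polynomial time using $4|I|^2$ isomorphism computations between the subtournaments on these sets.*

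*Proof.* For the second statement, restrict the coset on $I$ to the maps that respect the isomorphism types of the $V_i$. Consider the bijections between the disjoint unions that induce such a map and are isomorphisms on each part. They form a solvable coset. Keep those that preserve the relation of being copies of the same vertex. For the first statement, start instead from the direct product of the given cosets. ∎

Next we show that a moderately large solved set can be enlarged. The *trace* of $v\notin S$ on $S$ assigns to each $s\in S$ the color of $(s,v)$.

**Lemma 6.** *Let $\kappa\ge4$. Suppose that the coherent coloring is homogeneous and that every off-diagonal color is connected and has valence greater than $n/\kappa$. If $S\ne V$ and $|S|>\kappa^4$, then some class of vertices with equal trace on $S$ has size at most $n/\kappa$.*

*Proof.* Take $U$ and $(x,y)$ from Lemma 4, and let $G$ be the undirected graph underlying the color of $(x,y)$. It is regular with more than $n^2/\kappa$ edges, so its diameter is less than $2\kappa$.

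We average over geodesics, as in [3]. Between each unordered pair of vertices send one unit of flow, divided equally among the shortest paths. The load of an edge is a sum of entries of products of three matrices in the coherent algebra. Hence all edges have the same load, which is at most $\kappa^2$. At least $|S||V\setminus S|/\kappa^2$ edges therefore leave $S$.

The submatrix $M$ of $U$ on $S\times(V\setminus S)$ has $\|M\|\le1$, so
$$\operatorname{rank}M\ge\|M\|_F^2\ge \frac{|S||V\setminus S|}{4\kappa^2n}.$$
Equal traces give equal columns. Thus some class has size at most $4\kappa^2n/|S|\le n/\kappa$. ∎

We also need to compare families of cosets. The following is a version for solvable groups of a problem studied in [21] (see also [10]).

**Lemma 7.** *Let $\Gamma\le\operatorname{Sym}(\Omega)$ be solvable, and let $\mathcal C,\mathcal C'$ be multisets of left cosets of subgroups of $\Gamma$. Then $\{g\in\Gamma: g\mathcal C=\mathcal C'\}$ can be computed in polynomial time.*

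*Proof.* Multiplicities can be enforced at the end as a coloring, so we ignore them. For $W\subseteq\Omega$, let $\mathcal C|_W$ be the set of restrictions $(aH)|_W$ with $aH\in\mathcal C$.

We describe a recursive procedure. Its input comprises the two families, a group $N\le\Gamma$ containing all their subgroups $H$, disjoint $N$-invariant sets $W,Z$, and a coset of elements that map $\mathcal C|_W$ to $\mathcal C'|_W$. It returns those elements that also map $\mathcal C|_{W\cup Z}$ to $\mathcal C'|_{W\cup Z}$. We start with $N=\Gamma$, $W=\emptyset$ and $Z=\Omega$.

If $Z=\{v\}$, a restriction to $W\cup Z$ is just a pair $((aH)|_W,a(v))$, and Theorem 3 applies. If $N$ is intransitive on $Z$, we process its orbits one after another.

Otherwise, let $N_0$ be the kernel of $N$ on a system of $t$ maximal blocks in $Z$. Its index is at most $t^4$. Obtain $\mathcal D,\mathcal D'$ by splitting each $aH$ into cosets of $H\cap N_0$. Since $N_0$ is defined by the action on $Z$, every solution maps $\mathcal D|_{W\cup Z}$ to $\mathcal D'|_{W\cup Z}$. We proceed in three steps.

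1. For every subgroup $H$ of either family, list all cosets of $(H\cap N_0)|_W$ inside the members of $\mathcal C|_W$ with group $H|_W$. Do the same for $\mathcal C'$. The current coset maps the first list onto the second, so Theorem 3 selects the elements that map $\mathcal D|_W$ to $\mathcal D'|_W$.
2. Call the procedure for $N_0$ and $\mathcal D,\mathcal D'$.
3. View the members of $\mathcal C|_{W\cup Z}$ as hyperedges on $\mathcal D|_{W\cup Z}$ and apply Theorem 3.

In step 2 the families grow by a factor of at most $t^4$, while the orbits shrink by a factor of at least $t$. So the families never grow by more than $|\Omega|^4$, and there are $O(|\Omega|)$ calls. ∎

## 4 Closure systems

We now describe the only obstruction to finding a large solved set.

**Definition 2.** A *closure system* of length $\ell$ and width $K$ on an $n$-vertex tournament assigns a set $\langle P\rangle$, called a *flat*, to every set $P$ of at most $\ell$ vertices. It also specifies a collection of tournament isomorphisms between flats, called *symmetries*. Two tuples are *conjugate over* a flat $S$ if a symmetry that fixes $S$ pointwise maps one to the other. The *cell* of $v\notin S$ over $S$ is the set of its conjugates over $S$. We require the following.

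- **(C1)** $P\subseteq\langle P\rangle$ and $|\langle P\rangle|\le K$. If $Q\subseteq\langle P\rangle$, then $\langle Q\rangle\subseteq\langle P\rangle$.
- **(C2)** The symmetries include the identity maps and are closed under composition, inversion and restriction to flats. They satisfy $\psi\langle Q\rangle=\langle\psi Q\rangle$.
- **(C3)** If a symmetry $\psi$ has domain $\langle P\rangle$ with $|P|<\ell$, then there is a permutation $v\mapsto v'$ of the vertices such that, for each $v$, some symmetry extending $\psi$ maps $v$ to $v'$.
- **(C4)** If $|P|<\ell$, every cell over $\langle P\rangle$ has at least $n/K$ vertices.

**Lemma 8.** *Let $2\ell+2\le K<n/\kappa$, and suppose that $T$ has no closure system of length $\ell$ and width $K$. Then we can either certify $T\not\cong T'$, or find a tuple $P$ of length at most $2\ell+2$ and a set of more than $K$ vertices that is solved for $P$ and every tuple $P'$. This takes $n^{O(\ell)}$ steps and isomorphism computations on at most $n/\kappa$ vertices.*

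*Proof.* Put $L=2\ell+2$. For each tuple $P$ of at most $L$ distinct vertices of either tournament we maintain a set $S(P)$, initially the entries of $P$. A *subtuple* is a rearrangement of some of the entries. We will always have $S(Q)\subseteq S(P)$ for subtuples $Q$ of $P$.

In one round we compute the largest family of sets $I(P,P')$ of isomorphisms $S(P)\to S(P')$ taking $P$ to $P'$, where $P,P'$ range over both tournaments, such that each $\psi\in I(P,P')$ satisfies two conditions:

1. It restricts to a member of $I(Q,Q')$ for corresponding subtuples $Q,Q'$.
2. If $|P|<L$, there is a bijection $v\mapsto v'$ between the vertices outside $P$ and outside $P'$ such that $\psi$ extends to a member of each $I(Pv,P'v')$.

We start with all isomorphisms taking $P$ to $P'$. We then alternately enforce condition 1, in order of increasing length, and condition 2. The family stays closed under composition and inversion, so its sets are solvable cosets. A coset that changes at least halves, so there are $n^{O(\ell)}$ passes.

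Condition 1 is handled by Theorem 3. For condition 2, identify $S(P')$ with $S(P)$ through one member of $I(P,P')$. Group the tuples $Pv$ and $P'v'$ into classes according to whether $I$ is nonempty between them, and choose a reference tuple $R$ in each class. Restricting $I(R,Pv)$ to $S(P)$ gives a left coset $\Lambda_v$ in $I(P,P)$, and $\Lambda'_{v'}$ is defined likewise. A map $\psi$ extends to $I(Pv,P'v')$ exactly when the classes agree and $\psi\Lambda_v=\Lambda'_{v'}$. So Lemma 7, applied class by class, enforces condition 2.

For $|P|<L$, call $v,w\notin S(P)$ *twins over $P$* if a member of $I(Pv,Pw)$ is the identity on $S(P)$. The coset $I(P,P')$ acts on twin classes, so the set of these classes is solved. Let $S^+(P)$ consist of $S(P)$ and all twin classes of size at most $n/\kappa$ over subtuples of $P$. It is solved by Lemma 5.

If $T$ and $T'$ behave differently, they are not isomorphic. If some $S^+(P)$ has more than $K$ vertices, we are done. Otherwise we replace $S$ by $S^+$ and begin a new round. There are $n^{O(\ell)}$ rounds, provided that $S^+=S$ never occurs.

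Suppose that $S^+=S$. Then all twin classes have more than $n/\kappa$ vertices. We claim that $S(Px)=S(P)$ if $x\in S(P)$ and $|P|\le L-2$. Suppose $y\in S(Px)\setminus S(P)$, and let $y'$ be a twin of $y$ over $P$. The witnessing map extends to a member of $I(Pyx,Py'x)$, which preserves $S(Px)$. So the whole twin class lies in $S(Px)$, contradicting $|S(Px)|\le K$.

Thus $\langle P\rangle=S(P)$ satisfies (C1). If $Q\subseteq S(P)$ and $\psi\in I(P,P')$, then extending $\psi$ by the entries of $Q$ and restricting shows that $\psi|_{S(Q)}\in I(Q,\psi Q)$. This gives (C2), and condition 2 gives (C3). The cells are the twin classes. Taking $\kappa\le K$, as we do throughout, we obtain (C4), contrary to the hypothesis. ∎

Undirected graphs can have long and narrow closure systems. An instructive example is the graph of a symplectic form over $\mathbb F_2$, with linear span as closure and isometries as symmetries. Our main combinatorial result is that tournaments cannot.

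**Theorem 9.** *There is a constant $c$ such that, for large $n$, no $n$-vertex tournament has a closure system of length $\lceil c\log\log n\rceil$ and width $n^{1/c}$.*

## 5 Points and the sizes of cells

In Sections 5–8 we assume that such a system exists, with $K=n^{1/c}$. Constants in $O(\cdot)$ do not depend on $c$. Every flat that occurs is generated by $O(\log\log n)$ vertices, and $K$ occurs only with bounded exponents. Hence for large $c$ and $n$ the axioms always apply, and terms $K^{O(1)}/\sqrt n$ are negligible compared with terms $K^{-O(1)}$.

We write $\langle SQv\rangle$ for the closure of $S\cup Q\cup\{v\}$. A tuple is *independent over $S$* if no entry lies in the closure of $S$ and the preceding entries. A function of tuples is *invariant over $S$* if it is constant on conjugacy classes over $S$.

**Lemma 10.**

1. *Summing an invariant function over one argument gives an invariant function.*
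2. *A $t$-tuple that is independent over $S$ has at least $(n/K)^t$ conjugates over $S$. A uniformly random conjugate is independent over a given flat $S'\supseteq S$ with probability at least $1-tK^2/n$.*
3. *If $y\in\langle Sx\rangle\setminus S$, then $x\in\langle Sy\rangle$.*

*Proof.* Part 1 is immediate from (C3). For part 2, choose the entries in order. The images of the next entry under the extensions of a given symmetry form a cell. By part 1, the next entry of a random conjugate is uniform on its at least $n/K$ possible values, and a flat contains at most $K$ of them. If part 3 failed, $(y,x)$ would have at least $(n/K)^2$ conjugates over $S$. But each conjugate has $y'\in\langle Sx'\rangle$, so there are at most $nK$. ∎

By part 3 the flats form a matroid, and we use its submodular rank function $\operatorname{rk}$. By (C2), (C3) and part 1, symmetries preserve all properties and counts defined in terms of flats and conjugacy.

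A *frame* is a flat $B$ together with a cell $W$ over $B$. Its *points* are the sets $W\cap\langle Bv\rangle$ with $v\in W$. They partition $W$ into sets of equal size. The tournament on $W$ is regular, so this size is odd. Majority vote therefore defines a regular tournament on the set $X$ of points, and $m=|X|\ge n/K^2$.

When a frame is fixed, we adopt the following conventions. Flats contain $B$, symmetries fix $B$ pointwise, and ranks are taken over $B$. Cells are cells of points, $|S|$ is the number of points in a flat $S$, and $\mu(Y)=|Y|/m$. We put
$$f(k)=\max\{\log(1/\mu(Y)) : Y\text{ is a cell over a flat of rank at most }k\},\qquad d=f(1).$$
Then $f(0)=0$ and $f(k)\le\log K$. As in Lemma 10, a $t$-tuple of points that is independent over a flat of rank $k$ has at least $(m2^{-f(k+t-1)})^t$ conjugates over it.

**Lemma 11.** *Every frame satisfies*
$$f(k+1)\ge f(k)+1\qquad\text{and}\qquad f(k+i)\ge f(k)+f(i)-d-2.$$
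*Some frame, with $B$ generated by $O(\log\log n)$ vertices, also satisfies $f(2)\ge 3d/2$.*

*Proof.* Let $Y$ be a cell over $Q$ that attains $f(k)$, and let $x\in Y$. The tournament on $Y$ is regular. So the out-neighbors of $x$ form less than half of $Y$ and contain a cell over $\langle Qx\rangle$. This proves the first inequality.

All points are conjugate, so $f(i)$ is attained by the cell of $x$ over some flat $P$. Let $P'$ be spanned by a random conjugate over $\langle x\rangle$ of a basis of $P$, and let $Y'$ be the cell of $x$ over $P'$. The probability that $y\in Y'$ is invariant over $\langle x\rangle$, and its sum over $y$ is $m2^{-f(i)}$. For $y\neq x$ it is therefore at most $2^{d-f(i)}$. By Markov's inequality, $|Y\cap Y'|\le 2^{d-f(i)+2}|Y|$ with probability at least $1/2$. By Lemma 10, $x\notin\langle QP'\rangle$ with probability greater than $1/2$. When both hold, the cell of $x$ over $\langle QP'\rangle$ gives the second inequality.

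For the last statement, start with any frame on $\langle\emptyset\rangle$. Let $Y$ be a cell over $B'$ that attains $f(1)$. Let $W'$ be a cell of vertices over $B'$ that meets a point of $Y$. Then $y\mapsto W'\cap\langle B'y\rangle$ maps $Y$ onto the points of the frame $(B',W')$, with fibers of equal size. Taking preimages of cells shows that the new frame has $d'\le f(2)-d$. So $d$ halves as long as $f(2)<3d/2$. Since $1\le d\le\log K$ in every frame, this happens $O(\log\log n)$ times. ∎

Fix such a frame, and let $U$ be the matrix of Lemma 4 for the tournament on $X$. It is invariant over $B$. Call $x,y$ *adjacent* if $|U(x,y)|,|U(y,x)|\ge1/(2\sqrt m)$. Every point is adjacent to a whole cell, and hence to points outside any given flat.

**Lemma 12.**

1. *All entries of $U$ satisfy $U(x,y)^2\le2^d/m$.*
2. *If $M$ is invariant over $S$ and $y\notin\langle Sx\rangle$, then $|M(x,y)|\le\|M\|\sqrt{K/m}$.*
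3. *A flat of rank $k$ has at most $2^{f(k)}$ points.*

*Proof.* Row $x$ of a matrix that is invariant over $S$ is constant on the cells over $\langle Sx\rangle$. This gives parts 1 and 2. The rows of $U$ indexed by a flat $S$ are orthonormal. By part 1 they remain linearly independent when the at most $K$ columns in $S$ are deleted. They are constant on the cells over $S$, of which there are at most $2^{f(k)}$. ∎

## 6 Four-point correlations

In the symplectic example, four columns of the Hadamard matrix are correlated when the four vectors sum to zero. In this section we find such a quadruple in our closure system. Put
$$R=\lceil\log\log n\rceil+1,\qquad q=7R,\qquad \varphi=f(q).$$
Lemma 11 gives $q\le\varphi\le\log K$ and $d\le2\varphi/3$. Define the symmetric function
$$\gamma(x_1,x_2,x_3,x_4)=m\sum_y U(y,x_1)U(y,x_2)U(y,x_3)U(y,x_4).$$
For fixed $x_1,x_2$ this is a matrix of norm at most $2^d$. Hence
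$$\sum_{x_4}\gamma^2\le4^d,\qquad\text{and}\qquad|\gamma|\le2^d\sqrt{K/m}\ \text{ if }x_4\notin\langle x_1x_2x_3\rangle.\tag{1}$$

**Theorem 13.** *There are four points with $|\gamma|>2^{-14\varphi}$ such that any three are independent and span the fourth.*

*Proof.* By (1) it suffices to find a quadruple of rank at least 3 with $|\gamma|>2^{-14\varphi}$. Suppose there is none, and put $\tau=2^{-11\varphi}$. Two distinct points extend to at most $K^2$ quadruples of rank 2, so (1) gives
$$\sum_{x_3,x_4}|\gamma|^3\le\tau m\quad(x_1\ne x_2),\qquad\sum_{x_1,\dots,x_4}\gamma^4\le\tau m^3.\tag{2}$$

*Claim 1.* Let $P\subseteq S$ be flats with $\operatorname{rk}S\le q-3$. Let $\bar y=(y_1,y_2,y_3)$ be independent over $S$, and let $Y$ be a cell over $S$. Let $x_1,\dots,x_N\notin\langle S\bar y\rangle$ lie in distinct cells $Y_1,\dots,Y_N$ over $P$. Suppose that each $x_i$ is adjacent to $y_1,y_2,y_3$ and to a point of $Y\setminus\langle Sx_i\rangle$. Then $Y\setminus\langle S\bar y\rangle$ meets at least $N+1$ cells over $\langle P\bar y\rangle$.

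To prove this, put
$$v(x)=m^{3/2}\,U(y_1,x)U(y_2,x)U(y_3,x),\qquad w_i=U(\mathbf 1_{Y_i}v),$$
and let $w_0$ be the all-ones vector. The vectors $w_0,\dots,w_N$ are invariant over $\langle P\bar y\rangle$. So it suffices to show that they are linearly independent on $Y\setminus\langle S\bar y\rangle$.

For the moment let $\bar y$ be uniform in $X^3$. Then $\mathbb E\,v(x)v(x')=\delta_{xx'}$, and the fourth moments of $v$ are the values $\gamma^3$. By (2), for $\|M\|\le1$ and $i\ge1$,
$$\mathbb E\Big(\sum_{x\ne x'}M(x,x')v(x)v(x')\Big)^2\le\tau m\|M\|_F^2\le\tau m^2,$$
$$\mathbb E\sum_x w_i(x)^4\le\frac1m\sum\gamma^4\le\tau m^2,\qquad \mathbb E\Big(\sum_{x\in Y}w_i(x)\Big)^2\le m.$$
If $M$ is invariant over $S$, then so are these three random variables, as functions of $\bar y$. The conjugates of our triple have probability at least $2^{-3\varphi}$. So for our triple the three bounds hold with an additional factor $2^{3\varphi}$.

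For $i,j\ge1$, the inner product of $w_i$ and $w_j$ on $Y$ is $v^{\top}Mv$, where
$$M=\operatorname{diag}(\mathbf 1_{Y_i})\,U^{\top}\operatorname{diag}(\mathbf 1_Y)\,U\operatorname{diag}(\mathbf 1_{Y_j}).$$
The off-diagonal entries of $M$ contribute at most $2^{-4\varphi}m$. The diagonal entries contribute nothing if $i\ne j$. If $i=j$, they contribute
$$\sum_{x\in Y_i}v(x)^2\sum_{x'\in Y}U(x',x)^2\ge2^{-2\varphi-8}m.$$
Indeed, the cell of $x_i$ over $\langle S\bar y\rangle$ has at least $2^{-\varphi}m$ points. Each of them has $v(x)^2\ge2^{-6}$ and at least $2^{-\varphi}m$ adjacent points in $Y$.

The flat $\langle S\bar y\rangle$ has at most $2^\varphi$ points. By the fourth-moment bound and Cauchy–Schwarz, deleting them changes each inner product by at most $2^{-3.5\varphi}m$. The inner products of $w_0$ with the other vectors are negligible. The Gram matrix thus has diagonal entries $\Omega(2^{-2\varphi}m)$, off-diagonal entries $O(2^{-3.5\varphi}m)$, and order at most $2^\varphi+1$. It is diagonally dominant, which proves the claim.

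Call a point $z$ *$(N,t)$-rich* for a flat $P\not\ni z$ if the following holds. For every flat $S$ of rank at most $t$ with $\operatorname{rk}\langle SPz\rangle=\operatorname{rk}S+\operatorname{rk}P+1$, the cell of $z$ over $S$ contains $N$ points outside $\langle SP\rangle$ that lie in distinct cells over $P$. Symmetries preserve richness. Fix adjacent points $x,x'$. Both are $(1,q)$-rich for $B$.

*Claim 2.* Suppose that $(x,x')$ is independent over $P$ and both points are $(N,t)$-rich for $P$, where $t\ge7$ and $\operatorname{rk}P+t\le q$. Then the same holds with $(N(N+1),t-7)$ for some flat $P'$ of rank $\operatorname{rk}P+6$.

Choose a triple $\bar y$ adjacent to $x$ and a triple $\bar y'$ adjacent to $x'$, jointly independent over $\langle Pxx'\rangle$. Put $P'=\langle P\bar y\bar y'\rangle$. By symmetry it suffices to treat $x'$. Let $S$ be a flat of rank at most $t-7$ as in the definition of richness. Replacing $x$ by a conjugate over $\langle P'x'\rangle$, we may assume $x\notin\langle SP'x'\rangle$. Put $S_1=\langle S\bar y'\rangle$.

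Apply the richness of $x'$ to the flat $\langle S_1\bar yx\rangle$. It yields $N$ conjugates $z$ of $x'$ over this flat, outside $\langle PS_1\bar yx\rangle$ and in distinct cells over $P$. Each is adjacent to $x$.

For each $z$, apply the richness of $x$ to $\langle S_1\bar yz\rangle$. It yields points $x_1,\dots,x_N$ outside $\langle PS_1\bar yz\rangle$, in distinct cells over $P$ and adjacent to $\bar y$ and $z$. By exchange, $z\notin\langle PS_1x_i\rangle$. So Claim 1 applies to the cell of $z$ over $\langle PS_1\rangle$. This cell lies in the cell of $x'$ over $S$, and outside $\langle SP'\rangle$ it meets $N+1$ cells over $P'$. Different $z$ give different cells, which proves the claim.

After $R$ applications of Claim 2 we have a flat with at least $2^{2^{R-1}}\ge n$ cells over it. But there are at most $K$. ∎

## 7 Small cells and large flats

For $Y\subseteq X$, let $\Pi_Y=U\operatorname{diag}(\mathbf 1_Y)U^{\top}$. This is an orthogonal projection whose entries have absolute value at most $2^d\mu(Y)$. Two points $y,y'$ are in the same *block* over a flat $P$ if $\langle Py\rangle=\langle Py'\rangle$. We show that for a cell of nearly minimal size, $\Pi_Y$ has substantial weight inside the blocks.

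**Lemma 14.** *Let $Y$ be a cell over a flat $P$ of rank at most $k$, and put $\theta=2^{-f(k+8)}/\mu(Y)$. The sum of $|\Pi_Y(y,y')|$ over all pairs in a common block over $P$ is at least $2^{-O(\varphi)}\theta^3m$. In particular, some flat of rank at most $k+1$ has at least $2^{-O(\varphi)}\theta^3/\mu(Y)$ points.*

*Proof.* Put $\rho=2^{-14\varphi}$. Choose a conjugate $(x_1,\dots,x_4)$ of the quadruple from Theorem 13 such that $x_4\in Y$ and any three entries are independent over $P$.

For $i=1,2,3$ in turn, choose a conjugate of this quadruple over $\langle Px_i\rangle$. Let $a_i,b_i$ be its entries in the positions other than $i$ and $4$. We may assume that they are independent over everything chosen before. Put
$$Y_i=\{x:|\gamma(x,a_i,b_i,w)|>\rho\text{ for some }w\in Y\}.$$
Then $x_i\in Y_i$, and $|Y_i|\le4^d\rho^{-2}|Y|$ by (1).

The triple $(x_1,x_2,x_3)$ is independent over the flat spanned by $P$ and the six new points. All conjugates of the quadruple over this flat lie in $Y_1\times Y_2\times Y_3\times Y$. Hence
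$$\rho^2\big(m2^{-f(k+8)}\big)^3\le\sum_{Y_1\times Y_2\times Y_3\times Y}\gamma^2=m^2\sum_{y,y'}\Pi_Y(y,y')\prod_{i=1}^3\Pi_{Y_i}(y,y').$$
For pairs in different blocks, Lemma 12 gives $|\Pi_Y(y,y')|\le\sqrt{K/m}$. They contribute at most $\sqrt{K/m}\,\|\Pi_{Y_1}\|_F\|\Pi_{Y_2}\|_F\le\sqrt{Km}$ to the last sum, which is negligible. For the other pairs we use $|\Pi_{Y_i}(y,y')|\le2^{O(\varphi)}\mu(Y)$. This gives the first statement. The second follows from $|\Pi_Y(y,y')|\le2^d\mu(Y)$. ∎

The lemma also limits how much two cells can overlap.

**Lemma 15.** *In the setting of Lemma 14, let $Y'$ be a cell over a flat $P'$, and put $k_0=\operatorname{rk}P+\operatorname{rk}P'-\operatorname{rk}\langle PP'\rangle$. Then*
$$\mu(Y\cap Y')\le2^{O(\varphi)}\,\theta^{-7}\,2^{f(k_0+1)}\mu(Y)\mu(Y').$$

*Proof.* Obtain $M$ from $\Pi_Y$ by setting the entries between different blocks over $P$ to zero. Then $M$ is positive semidefinite and has at most $m2^{f(k+1)}$ nonzero entries. Lemma 14 and Cauchy–Schwarz give $\|M\|_F^2\ge2^{-O(\varphi)}\theta^7|Y|$.

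The function $u(x)=(U^{\top}MU)(x,x)$ is nonnegative and invariant over $P$. Its sum over a set $Z$ is $\operatorname{tr}(M\Pi_Z)$, and for $Z=Y$ this equals $\|M\|_F^2$. So $u\ge2^{-O(\varphi)}\theta^7$ on $Y$, and
$$2^{-O(\varphi)}\theta^7|Y\cap Y'|\le\sum_{y,y'}M(y,y')\Pi_{Y'}(y,y').$$
The terms with $y\in\langle PP'\rangle$ contribute at most $K^2$. Those with $y'\notin\langle P'y\rangle$ contribute at most $mK\sqrt{K/m}$. Both are negligible.

In the remaining terms, $y'$ lies in $\langle Py\rangle\cap\langle P'y\rangle$, which has rank at most $k_0+1$ by submodularity. There are at most $m2^{f(k_0+1)}$ such terms, and each is at most $4^d\mu(Y)\mu(Y')$. ∎

## 8 The symmetries of a large flat

In this section we prove Theorem 9. Let $\eta>0$ be a sufficiently small absolute constant. Apart from the bound on $k$ in the next lemma, the constants in $O(\cdot)$ do not depend on $\eta$. We first find a range of ranks in which $f$ stays essentially below a tangent line.

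**Lemma 16.** *There are integers $k,g$ and a real $s>0$ with $\eta^{-2}\le g\le k/10$ and $k=O(\eta^{-3}\log\log n)$ such that $\Delta=\eta sg$ satisfies $\Delta\ge\varphi+s$ and*
$$f(k+i)\le f(k)+si+\Delta\qquad(|i|\le3g).$$

*Proof.* Put $s_t=(1+\eta/10)^t\varphi/(100q)$ and $g_t=\lceil\eta^{-2}(1+\varphi/s_t)\rceil$. Let $G$ be the piecewise linear function with $G(0)=0$ whose piece $t=0,1,\dots$ has length $10g_t$ and slope $s_t$. Let $t^*$ be the first index with $s_{t^*}>\log n$. The pieces $0,\dots,t^*+2$ have total length $O(\eta^{-3}\log\log n)$. Choose an integer $k$ in this range that maximizes $f-G$, and suppose it lies in piece $t$.

Beyond piece $t^*$ we have $f-G<0$, so $t\le t^*$. Lemma 11 gives $f(k+q)\ge f(k)+\varphi/4$, while $qs_1<\varphi/4$, so $t\ge1$. Put $s=s_t$ and $g=g_t$. The interval $[k-3g,k+3g]$ lies in the pieces $t-1,t,t+1$, where the slope differs from $s$ by at most $\eta s/10$. The inequality now follows from the maximality of $k$. ∎

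Solvability enters through the following lemma.

**Lemma 17.** *Let $\Gamma\le\operatorname{Sym}(\Omega)$ be solvable and $1\le b\le|\Omega|$. There are at most four elements of $\Omega$ whose pointwise stabilizer has an invariant set of size between $b$ and $2b$.*

*Proof.* If no orbit is larger than $b$, take a union of orbits. Otherwise take a maximal chain of blocks of imprimitivity in a larger orbit, and consecutive members $Z\subset Z'$ with $|Z|\le b<|Z'|$. The stabilizer of $Z'$ acts primitively on the images of $Z$ in $Z'$. By Theorem 3, at most four of these images form a base. Fixing one element in each of them stabilizes every image of $Z$ in $Z'$. Take a suitable union of these images. ∎

Let $D$ be a flat spanned by points. For a flat $S\subseteq D$, let $\Gamma_S$ be the group of symmetries $D\to D$ that fix $S$ pointwise. It is solvable by Theorem 3. Let $N(S)$ be the number of images of $D$ under symmetries that fix $S$ pointwise.

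The *cost* of a point $z\in D\setminus S$ over $S$ is $\log(|\Gamma_Sz|/\mu(Y))$, where $Y$ is the cell of $z$ over $S$. The cost of a basis $u_1,\dots,u_h$ of $D$ over $S$ is the sum of the costs of $u_i$ over $\langle Su_1\dots u_{i-1}\rangle$.

**Lemma 18.** *If a basis of $D$ over $S$ has length $h$ and cost $\omega$, then $\log N(S)\ge h\log m-\omega$.*

*Proof.* Let $z$ be the first entry. Count the pairs $(\psi D,\psi z)$, where $\psi$ fixes $S$ pointwise. Their number is $N(S)|\Gamma_Sz|$. Every point of the cell $Y$ of $z$ occurs as some $\psi z$. It occurs together with every image of $\psi D$ under a symmetry fixing $\psi\langle Sz\rangle$ pointwise, and by invariance there are $N(\langle Sz\rangle)$ such images. Thus $N(S)|\Gamma_Sz|\ge|Y|\,N(\langle Sz\rangle)$, and induction finishes the proof. ∎

*Proof of Theorem 9.* Take $k,g,s,\Delta$ from Lemma 16. Together with Lemma 11 it gives
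$$f(i)\le si+O(\Delta)\qquad(i\le3g).\tag{3}$$

*(A large flat.)* Apply Lemma 14 to a cell that attains $f(k)$. It yields a flat of rank at most $k+1$ with $2^{f(k)-O(\Delta)}$ points. As long as a proper subflat contains a fraction of at least $1-2^{-\Delta}$ of the points, pass to it. Since $2^\Delta\ge2^q\geq 2(k+1)$, we lose at most half of the points in total.

Call the result $D$, and put $r=\operatorname{rk}D$ and $\lambda=\log|D|$. By Lemmas 12 and 16 we have $r>k-g\ge9g$, $\lambda\ge2sg$, and
$$f(r-i)\le\lambda-si+O(\Delta)\qquad(0\le i\le2g).\tag{4}$$
From now on, all flats that we choose lie in $D$, and coranks refer to $D$.

If $S$ has corank $h$, then $D$ has at least $2^{(\lambda-\Delta)h}$ bases over $S$. So does each of its $N(S)$ images, and a basis determines the image. Hence $N(S)\le(m2^{\Delta-\lambda})^h$, and Lemma 18 shows that
$$\text{every basis of $D$ over $S$ has cost at least }h(\lambda-\Delta).\tag{5}$$

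*(Invariant sets.)* Apply Lemma 17 to $\Gamma_B$, acting on the points of $D$, for $b=2^\Delta,2^{2\Delta},\dots$ up to $2^{2sg}$. The fixed points span a flat $A$ of rank $O(1/\eta)=O(\Delta/s)$. Taking unions of the invariant sets, we obtain $\Gamma_A$-invariant sets $E_1\subseteq\dots\subseteq E_g=E$ with
$$si\le\log|E_i|\le si+O(\Delta).$$
By (3) and Lemma 12, we can choose them so that $E_i$ has rank at least $i$ over $A$. Choose $z_i\in E_i$ such that $z_1,\dots,z_g$ are independent over $A$.

Let $S\supseteq A$ have corank $h\le2g$. By (4), a basis over $S$ with entries $u_i\in E_{t_i}$ has cost at most
$$h\lambda-\frac{sh^2}2+s\sum_it_i+O(g\Delta).\tag{6}$$

Put $\Delta'=\sqrt\eta\,sg$. We claim that $E$ has rank at most $g+O(\Delta'/s)$. Suppose that $z_1,\dots,z_g$ extend by $a\le g$ points of $E$ to a tuple that is independent over $A$. This tuple is a basis of $D$ over some flat $S\supseteq A$. By (6) its cost is at most $(g+a)\lambda-sa^2/2+O(g\Delta)$. So (5) gives $a=O(\sqrt\eta\,g)$, as claimed.

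Call $S\supseteq A$ a *complement* if $z_1,\dots,z_g$ is a basis of $D$ over $S$. Let $F$ contain a complement and have corank $t$. Then $\langle FE\rangle=D$, so $F\cap\langle E\rangle$ has rank at most $g-t+O(\Delta'/s)$. By (3),
$$|F\cap E|\le2^{-st+O(\Delta')}|E|.\tag{7}$$
Fix an integer $e=\Theta(\Delta'/s)$ so large that every such $F$ of corank at least $e$ contains less than a tenth of $E$. By (4) we may also assume that every flat of corank at least $e$ contains less than a third of $D$.

*(Large orbits in small cells.)* Let $C$ be a large constant. Call $z\in E\setminus F$ *tight* over $F$ if its cost over $F$ is at least $\lambda-C\Delta'$. We claim that every complement $S$ extends by fewer than $e$ points to a flat $F$ over which at least $7/10$ of $E$ is tight.

Otherwise we can choose $u_1,\dots,u_e\in E$ such that $u_i$ is not tight over $\langle Su_1\dots u_{i-1}\rangle$ and lies outside $\langle Su_1\dots u_{i-1}z_1\dots z_{g-2e}\rangle$. Complete these points to a basis over $S$ by $z_1,\dots,z_{g-2e}$ and $e$ further points $z_i$. By (6), the completion costs at most $(g-e)\lambda+O(se^2+g\Delta)$. The whole basis thus costs at most $g\lambda-Ce\Delta'+O(e\Delta')$. For large $C$ this contradicts (5).

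A tight point over such a flat $F$ has its orbit inside $E$, and the size of its cell $Y$ is bounded from below by (4). Therefore
$$|\Gamma_Fz|\ge2^{sg-O(\Delta')}\qquad\text{and}\qquad\mu(Y)\le2^{-\lambda+sg+O(\Delta')}.\tag{8}$$

*(Two complements.)* Put $j=\lfloor g/2\rfloor$. Choose a complement $S$ and a flat $S_0$ with $A\subseteq S_0\subseteq S$ and $\operatorname{rk}S_0=\operatorname{rk}S-j$. The flats $\langle S_0z_1\dots z_g\rangle$ and $\langle Sz_1\dots z_{g-j}\rangle$ both have corank $j$. By the choice of $e$, there are $j-e$ points that are independent over each of them. Together with $S_0$ and $e$ elements of $S$, they span a second complement $S'$. The flat $\langle SS'\rangle$ has corank $g-j+e$, and $z_1,\dots,z_{g-j}$ are independent over it.

Extend $S$ and $S'$ to flats $F$ and $F'$ as above, and put $H=\langle FF'\rangle$. Its corank $h$ satisfies $|h-(g-j)|\le e$. There is a basis over $H$ consisting of points among $z_1,\dots,z_{g-j}$ and at most $3e$ other points $z_i$. Lemma 18 and (6) give
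$$\log N(H)\ge h(\log m-\lambda)-O(g\Delta').\tag{9}$$

At least $2/5$ of $E$ is tight over both $F$ and $F'$. By (8), these points lie in $2^{O(\Delta')}$ cells over each of the two flats. So there are cells $Y$ over $F$ and $Y'$ over $F'$, both satisfying (8), such that $Z=E\cap Y\cap Y'$ has at least $2^{sg-O(\Delta')}$ points.

Apply Lemma 15 to $Y$ and $Y'$. Here $k_0\le r-g-j+3e$, and $\theta\ge2^{-O(\Delta')}$ by (4) and (8). We obtain
$$\mu(Y\cap Y')\le2^{-\lambda+s(g-j)+O(\Delta')}.$$

By (7) there is an $e'=O(\Delta'/s)$ such that flats containing $H$ of corank at least $e'$ contain at most half of $Z$. So $D$ has at least $(|Z|/2)^{h-e'}2^{(\lambda-\Delta)e'}$ bases over $H$ whose first $h-e'$ entries lie in $Y\cap Y'$. Symmetries that fix $H$ pointwise preserve membership in $Y$ and $Y'$, so the same holds for each of the $N(H)$ images of $D$. Altogether there are only $|Y\cap Y'|^{h-e'}m^{e'}$ such tuples. Hence
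$$\log N(H)\le h(\log m-\lambda)-(h-e')sj+O(g\Delta').$$
Together with (9) this gives $sg^2/5\le O(\sqrt\eta\,sg^2)$, which is false for small $\eta$. ∎

## 9 Assembling the algorithm

*Proof of Theorem 1.* Take $c\ge2$ from Theorem 9, and put $K=n^{1/c}$, $\kappa=K^{1/4}$ and $\ell=\lceil c\log\log n\rceil$. Tournaments of bounded size are handled by brute force. We compute the coherent colorings of $T$ and $T'$, and we reject whenever the two inputs behave differently. It suffices to solve $V$, either outright or for a fixed tuple $P$ and every choice of $P'$.

*(The case of several diagonal colors.)* Solve each vertex color class recursively and apply Lemma 5.

In the remaining cases the coloring is homogeneous, so $n$ is odd.

*(The case of a disconnected color.)* The $b$ components of a disconnected off-diagonal color have equal odd size, and $3\le b\le n/3$. Majority vote defines a tournament on the components. We solve it recursively and apply Lemma 5.

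*(The case of a connected color of valence at most $n/\kappa$.)* Let $P$ be a single vertex. Using Lemma 5, repeatedly add to the solved set the out-neighborhoods of its vertices in this color. A connected regular digraph is strongly connected, so we reach $V$.

*(The remaining case.)* Lemma 8 and Theorem 9 provide a tuple $P$ and a solved set $S$ with $|S|>\kappa^4$. The traces on $S$ form a hypergraph, so Theorem 3 solves the set of trace classes. Using Lemma 5, add all trace classes of size at most $n/\kappa$ to $S$. By Lemma 6 there is at least one unless $S=V$. We reach $V$ after at most $n$ repetitions.

Let $t(n)$ be the running time. Up to an additive polynomial, the first case costs $\sum_i t(n_i)$, where $\sum_i n_i=n$ and all $n_i<n$. The second case costs $t(b)+4b^2t(n/b)$. The last two cost $n^{O(\ell)}\,t(n^{1-1/(4c)})$. By induction, $t(n)=O(n^{a\ell})$ for a sufficiently large constant $a$. ∎

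Since the output is a solvable coset, Theorem 3 extends the bound to tournaments with colored vertices and arcs, and to tournaments with additional relations of bounded arity.

## 10 Conclusion

Theorem 1 does not put tournament isomorphism in P, and it does not address the conjecture of [20] for undirected graphs. The factor $\log\log n$ is the number of squarings needed to pass from a constant to a power of $n$. A polynomial bound by this method would require ruling out closure systems of constant length, including those in which $f$ grows exponentially from the start. Our algorithm also compares two inputs, and we leave canonical labeling within the same bound open.

The nonexistence proof uses the arcs only in Lemmas 4 and 11 and through the solvability of the groups $\Gamma_S$. For undirected graphs, closure systems exist, and the natural question is whether all long ones arise from vector spaces with forms or from pure sets. Theorem 13 is a first step in that direction, since it extracts an analogue of linear dependence from regularity alone.
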